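\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\fg{\mathfrak g}\def\fv{\mathfrak v}\def\fz{\mathfrak z}\def\fB{\mathfrak B}
\def\cH{\mathcal H}\def\cZ{\mathcal Z}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\eps{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Local spectral rigidity of $H$-type nilmanifolds}
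\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Riemannian metrics that are close to, and isospectral to, the metric of a compact $H$-type nilmanifold. No symmetry is assumed of the competing metric. Up to isometry these metrics are exactly the deformations by almost inner automorphisms found by Gordon and Wilson. When the center is one-dimensional those deformations are trivial, so the metric is spectrally isolated. In particular this holds for every closed three-manifold with Nil geometry. The proof computes the kernel of the X-ray transform of symmetric two-tensors over closed helical geodesics. At a nonzero central frequency the transform is a sum of weighted shifts, whose Laguerre weights are polynomials in the squared radius of the helix and vanish to different orders at radius zero. Heat invariants and a trace formula reduce the nonlinear problem to this linear one.
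\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be an $H$-type group with Lie algebra $\fg=\fv\oplus\fz$ and left-invariant Riemannian metric $g_0$ (Section \ref{s:htype}), and let $M=\Gamma\backslash G$ be its quotient by a lattice. Each linear map $B:\fv\to\fz$ defines another left-invariant metric,
\begin{equation}\label{e:gB}
g_B(\nu+\lambda,\nu+\lambda):=|\nu|^2+|\lambda+B\nu|^2,\qquad \nu\in\fv,\ \lambda\in\fz.
\end{equation}
By a theorem of Gordon and Wilson \cite{GW84}, the Laplacians of all the $g_B$ on $M$ have the same spectrum. Our question is whether any other metric near $g_0$ has this spectrum.

\begin{thmA}\label{t:A}
There is a neighborhood $\mathcal U$ of $g_0$ in the space of all smooth Riemannian metrics on $M$, with the $C^\infty$ topology, such that for $g\in\mathcal U$ the following are equivalent.
\begin{itemize}
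\item[(a)] $g$ is isospectral to $g_0$.
\item[(b)] $g$ is isometric to $g_B$ for some $B\in\Hom(\fv,\fz)$.
\end{itemize}
If $\dim\fz=1$, then both hold if and only if $g$ is isometric to $g_0$.
\end{thmA}

Theorem \ref{t:A} follows from Theorem \ref{t:main}, which for $\dim\fz=1$ covers every closed manifold locally isometric to $G$. We deduce that every continuous isospectral deformation of $g_0$, through arbitrary metrics, stays in the Gordon--Wilson family up to isometry (Corollary \ref{c:deform}).

A metric is \emph{locally audible}, or \emph{spectrally isolated}, if every nearby isospectral metric is isometric to it. Local audibility was proved for round spheres by Tanno \cite{Ta}, for flat manifolds by Kuwabara \cite{Ku}, and for hyperbolic manifolds by Sharafutdinov \cite{Sh}. Gordon, Schueth and Sutton \cite{GSS} remarked that they knew no example outside constant curvature. Lin, Schmidt and Sutton \cite{LSS} asked whether every closed locally homogeneous three-manifold is determined up to local isometry by its spectrum. Corollary \ref{c:nil} settles the local form of their question for Nil geometry.

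Nilmanifolds gave the first nontrivial continuous isospectral deformations \cite{GW84}, and their spectral rigidity has been studied within homogeneous classes. Ouyang and Pesce \cite{OP} showed that a continuous isospectral family of \emph{left-invariant} metrics on a two-step nilmanifold is of Gordon--Wilson type. Three-dimensional Riemannian nilmanifolds are determined by their spectra among nilmanifolds \cite{GW86} and among locally homogeneous three-manifolds \cite{LSS}. We have not found an earlier result that compares a non-flat nilmanifold with arbitrary nearby metrics. Some locality is needed in general, since there are isospectral $H$-type nilmanifolds that are not locally isometric \cite{Go}.

In negative curvature, isospectral deformations are excluded by tensor tomography over closed geodesics \cite{GK,CS}. The geodesic flow of $M$ is not hyperbolic: its closed geodesics come in large families and have conjugate points. For the integrable flows of generic Liouville tori, Henheik, Kaloshin, Li and Vig \cite{HKLV} prove rigidity under certain conformal deformations, and they state local audibility as a conjecture.

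Our method starts from Flynn's Fourier slice theorem \cite{Fl21,Fl23} for the sub-Riemannian X-ray transform of functions on $G$. A helical geodesic is invariant under a central translation. Integration over its translates is therefore a convolution on a quotient of $G$, and it sees the central frequencies that are trivial on that translation. At each of them it acts as a shift with Laguerre weights. We apply this idea to Riemannian helices that advance by an element of $\Gamma$ in one turn. They are closed in $M$, and they see every central frequency of $M$. For two-tensors several shifts appear together, and we separate them by continuing their weights polynomially to radius zero.

The passage to the linear problem follows the plan of \cite{Sh}, in which heat invariants make normalized differences of isospectral metrics converge. We extend this compactness from constant curvature to all locally homogeneous metrics. We then use Colin de Verdi\`ere's trace formula \cite{CdV73,CdV07}, at a wavelength proportional to the size of the perturbation, to show that the limit has vanishing X-ray transform. Traces are used in a related way to detect families of closed orbits in \cite{HZ,HKLV}.

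Section \ref{s:results} states the results. Section \ref{s:closed} studies closed geodesics, and Section \ref{s:fourier} analyzes the transform one frequency at a time. Section \ref{s:proofs} contains the proofs of the main theorems, and Section \ref{s:concl} lists what remains open. Appendix \ref{s:gauge} fixes the gauge.

\subsection{$H$-type manifolds}\label{s:htype}
Let $\fg=\fv\oplus\fz$ be a two-step nilpotent Lie algebra with an inner product, where $\fz$ is the center and $\fv=\fz^\perp$. For $\lambda\in\fz$ define $J_\lambda:\fv\to\fv$ by $\langle J_\lambda x,y\rangle=\langle\lambda,[x,y]\rangle$. The algebra is of \emph{$H$-type} \cite{Ka} if $J_\lambda^2=-|\lambda|^2$ for all $\lambda$. Put $\dim\fv=2n$, $\dim\fz=m$ and $d=2n+m$. Polarization shows that $J_\lambda$ and $J_{\lambda'}$ anticommute when $\lambda\perp\lambda'$, so $n$ is even if $m\ge2$. It also gives
\[
[\nu,J_\lambda\nu]=|\nu|^2\lambda,
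\]
so $\ad\nu:\fv\to\fz$ is onto for $\nu\ne0$. The group $G$ is $\fv\times\fz$ with product $(x,u)(x',u')=(x+x',u+u'+\frac12[x,x'])$.

Every isometry of $(G,g_0)$ is an orthogonal automorphism followed by a left translation \cite{Wi}. If a discrete group $\Pi$ of isometries acts freely and cocompactly, then $\Gamma:=\Pi\cap G$ is a lattice, normal and of finite index in $\Pi$ \cite{Au}.

\begin{definition}
An \emph{$H$-type manifold} is a closed manifold $M=\Pi\backslash G$ with the metric $g_0$, where for $m\geq2$ we require $\Pi=\Gamma$. We write $N:=\Gamma\backslash G$, and lift tensors from $M$ to $N$ when convenient.
\end{definition}

The group $\Lambda:=\Gamma\cap\fz$ is a lattice in $\fz$, and the projection $\Lambda_\fv$ of $\Gamma$ is a lattice in $\fv$. Their duals $\Lambda^*$ and $\Lambda_\fv^*$ consist of the vectors pairing with them into $2\pi\Z$.

We have $g_B=\Phi_B^*g_0$ for the automorphism $\Phi_B(x,u):=(x,u+Bx)$. Since $\ad x$ is onto for $x\neq0$, the map $\Phi_B$ is \emph{almost inner}: it sends each element to a conjugate. The theorem of \cite{GW84} says that pulling back a left-invariant metric by such an automorphism preserves the spectrum on $\Gamma\backslash G$. If $B\in\ad\fv$, then $g_B$ is the pullback of $g_0$ by a right translation. Let
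\[
\fB:=(\ad\fv)^\perp\subset\Hom(\fv,\fz),\qquad \dim\fB=2n(m-1).
\]

\subsection{Helices and the X-ray transform}
A curve $(x,u)$ has left-trivialized velocity $\dot x+v$, where $v:=\dot u-\frac12[x,\dot x]$. It is a geodesic if and only if $v$ is constant and $\ddot x=J_v\dot x$. For unit vectors $\nu\in\fv$, $\lambda\in\fz$ and $r>0$, this gives the \emph{helix} $c$ with velocity $p$,
\begin{equation}\label{e:helix}
c(\theta)=\Big(-re^{\theta J_\lambda}J_\lambda\nu,\ \theta\big(1+\tfrac{r^2}2\big)\lambda\Big),\qquad p(\theta)=re^{\theta J_\lambda}\nu+\lambda.
\end{equation}
Every geodesic with $\dot x\ne0$ and $v\neq0$ is a linearly reparameterized left translate of a helix. One turn multiplies $c$ by the central element $\pi(2+r^2)\lambda$. If $Z:=k\pi(2+r^2)\lambda$ lies in $\Lambda$ for an integer $k\geq1$, then $k$ turns of any left translate form a closed geodesic in $N$. We call it, and its image in $M$, a \emph{closed helix of type $(Z,k)$}. These exist exactly when $|Z|>2\pi k$, and their length is
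\begin{equation}\label{e:length}
\ell(Z,k)=2\pi k\sqrt{1+r^2}=\sqrt{4\pi k(|Z|-\pi k)}.
\end{equation}

Using the left-invariant frame, we regard a symmetric two-tensor $h$ on $N$ as a quadratic form $p\mapsto h(p,p)$ on $\fg$ with values in $C^\infty(N)$, and a one-form $w$ as a linear form. Elements of $\fg$ act on functions as left-invariant vector fields, and $R$ is the right regular representation of $G$ on $L^2(N)$.

\begin{definition}
For $Z\in\Lambda$ with $|Z|>2\pi$ and a unit vector $\nu\in\fv$, let $c$ be the helix \eqref{e:helix} of type $(Z,1)$. The \emph{X-ray transform} of $h$ is the function
\begin{equation}\label{e:xray}
I_{\nu,Z}h:=\int_0^{2\pi}R(c(\theta))\,h(p(\theta),p(\theta))\,d\theta\in C^\infty(N).
\end{equation}
Its value at $\Gamma y$ is the integral of $h$ along the closed geodesic $\Gamma y\,c(\theta)$.
\end{definition}

Let $\delta^*$ be the symmetrized covariant derivative of $g_0$ and $\delta$ its adjoint. Differentiating $w(p)$ along a geodesic gives
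\begin{equation}\label{e:dstar}
(\delta^*w)(p,p)=p\,w(p)+w(J_\lambda\nu),\qquad p=\nu+\lambda.
\end{equation}
Tensors $\delta^*w$ are called \emph{potential} and integrate to zero over closed geodesics. Tensors with $\delta h=0$ are called \emph{solenoidal}. Every smooth $h$ is the $L^2$-orthogonal sum of a smooth potential tensor and a smooth solenoidal one \cite{BE}.

The \emph{mixed block} of a left-invariant $h$ is the map $B$ with $h(\nu,\lambda)=\langle B\nu,\lambda\rangle$. For a left-invariant form $w=\langle X,\cdot\rangle$, formula \eqref{e:dstar} reads $(\delta^*w)(p,p)=-\langle[X,\nu],\lambda\rangle$. As $\delta h$ is left-invariant, pairing it with such $w$ shows that
\begin{equation}\label{e:solenoidal}
\text{a left-invariant $h$ is solenoidal if and only if its mixed block lies in $\fB$.}
\end{equation}

\section{Main Results}\label{s:results}

\begin{theorem}[Local Spectral Rigidity]\label{t:main}
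Let $(M,g_0)$ be an $H$-type manifold. There is a $C^\infty$ neighborhood of $g_0$ in which every metric isospectral to $g_0$ is isometric to $g_B$ for some $B\in\fB$. If $m=1$, then $g_0$ is locally audible.
\end{theorem}

Every left-invariant metric on the three-dimensional Heisenberg group is a constant multiple of an $H$-type metric. This gives the following.

\begin{corollary}[Nil Geometry]\label{c:nil}
Every closed Riemannian three-manifold modeled on Nil is locally audible.
\end{corollary}

\begin{corollary}[Isospectral Deformations]\label{c:deform}
Let $g(t)$, $0\le t\le1$, be a path of isospectral metrics on an $H$-type manifold, continuous in the $C^\infty$ topology, with $g(0)=g_0$. Then every $g(t)$ is isometric to some $g_B$. If $m=1$, every $g(t)$ is isometric to $g_0$.
\end{corollary}

Theorem \ref{t:main} rests on three results. The first is linear. Call $\cZ\subset\{Z\in\Lambda:|Z|>2\pi\}$ \emph{thick} if, for every primitive $Z_0\in\Lambda$, the set $\{q\in\N:qZ_0\in\cZ\}$ is infinite and has bounded gaps.

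\begin{theorem}[Kernel of the X-ray Transform]\label{t:kernel}
Let $h$ be a smooth solenoidal symmetric two-tensor on $N$.
\begin{itemize}
\item[1.] If $\cZ$ is thick and $I_{\nu,Z}h=0$ for all $Z\in\cZ$ and all $\nu$, then $h$ is left-invariant and vanishes on $\fz\times\fz$.
\item[2.] The tensor $h$ integrates to zero over every closed geodesic of $N$ if and only if $h=\frac{d}{ds}\big|_{s=0}\,g_{sB}$ for some $B\in\fB$.
\end{itemize}
\end{theorem}

Thus the X-ray transform of two-tensors over closed geodesics is solenoidally injective exactly when $m=1$. The second result produces a tensor to which this can be applied. We write $\|\cdot\|_k$ for the $H^k$ norm.

\begin{theorem}[Compactness]\label{t:compact}
Let $g_0$ be any locally homogeneous metric on a closed connected manifold, and let $g_j\to g_0$ and $g_j'\to g_0$ in $C^\infty$. Suppose that $g_j'$ is locally isometric to $g_0$ and has the same heat invariants as $g_j$. Suppose also that $f_j:=g_j-g_j'$ is nonzero and solenoidal for $g_0$. Then a subsequence of $f_j/\|f_j\|_0$ converges in $C^\infty$.
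\end{theorem}

The third result uses only those lengths at which the helices cannot cancel in the trace.

\begin{definition}
An element $Z\in\Lambda$ with $|Z|>2\pi$ is \emph{admissible} if $\ell(Z,1)\notin2\pi\Z$ and $n(k-1)$ is even for every type $(Z',k)$ with $\ell(Z',k)=\ell(Z,1)$.
\end{definition}

\begin{theorem}[Linearization]\label{t:linear}
Let $g_j=g_{B_j}+\eps_jh_j$ be metrics on an $H$-type manifold, all isospectral to $g_0$. Suppose that $B_j\to0$ in $\fB$, that $0<\eps_j\to0$, and that $h_j\to h$ in $C^\infty$. Then $I_{\nu,Z}h=0$ for every admissible $Z$ and every $\nu$.
\end{theorem}

\section{Closed Geodesics of $H$-type Manifolds}\label{s:closed}

\subsection{Index and nullity}
The closed geodesics of two-step nilmanifolds are described in \cite{Eb}. We need their index and nullity for the energy $E=\frac12\int_0^1|\dot c|^2dt$ on the free loop space. A closed helix of a given type in $N$ is determined by its initial point and a unit vector in $\fv$. So the closed helices of a given type form a compact manifold of dimension
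\[
D:=4n+m-1.
\]

\begin{lemma}\label{l:index}
A closed helix of type $(Z,k)$ in $M$ has nullity $D$ and index $2n(k-1)$. Any other closed geodesic whose length is not in $2\pi\Z$ has nullity less than $D$.
\end{lemma}

\begin{proof}
Lift the geodesic to a curve with $c(t+1)=\gamma c(t)$, where $\gamma\in\Pi$.

\emph{Case 1: $\gamma=(x_0,u_0)\in\Gamma$.} For a path $(x,u)$, the boundary condition says that $x(1)=x(0)+x_0$ and
\[
\int_0^1v\,dt=\rho(x):=u_0+\tfrac12[x_0,x(0)]-\tfrac12\int_0^1[x,\dot x]\,dt.
\]
Take as coordinates on such paths the curve $x$, the mean-zero function $v-\rho(x)$, and $u(0)$. Then
\[
2E=\int|\dot x|^2+|\rho(x)|^2+\int|v-\rho(x)|^2.
\]
The last term is positive definite in the second coordinate, and $u(0)$ contributes $m$ to the nullity. At a geodesic $v=\rho(x)$, and the Hessian in $x$ is the following form on periodic $y$:
\[
Q(y)=\int|\dot y|^2-\int\langle J_vy,\dot y\rangle+\Big|\int[y,\dot x]\Big|^2.
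\]
If $v=0$, only constants can be null, so the nullity is at most $2n+m<D$.

If $v\ne0$, put $J=J_{v/|v|}$ and expand $y=\sum_{j\in\Z}e^{2\pi jtJ}y_j$ with $y_j\in\fv$. Then
\[
Q(y)=\sum_j2\pi j(2\pi j-|v|)\,|y_j|^2+\Big|\int[y,\dot x]\Big|^2.
\]
The velocity $\dot x=e^{t|v|J}\dot x(0)$ is periodic, so either $\dot x=0$ or $|v|=2\pi k$ for some $k\ge1$. If $\dot x=0$, the length is $|v|$, and the nullity is $2n+m$ unless $|v|\in2\pi\Z$.

If $\dot x\neq0$, then $x_0=\int\dot x=0$, and $c$ is a closed helix of type $(u_0,k)$. The component of $\int[y,\dot x]$ along $v$ is $\langle Jy_k,\dot x(0)\rangle$. The other components depend only on $y_{-k}$, because $J_{\lambda'}$ anticommutes with $J$ for $\lambda'\perp v$. Hence $Q$ is negative exactly on the modes $1\le j<k$. Its kernel consists of the mode $j=0$ and a hyperplane in the mode $j=k$. The index is $2n(k-1)$, and the nullity is $m+2n+(2n-1)=D$.

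\emph{Case 2: $\gamma\notin\Gamma$.} Here $m=1$ and $D=2d-2$. The automorphism part $A\neq1$ of $\gamma$ has at least two eigenvalues different from $1$, counted with multiplicity. Indeed, either $A$ fixes $\fz$ and is complex linear on $\fv$, or it reverses $\fz$ and is conjugate linear on $\fv$.

The nullity equals $\dim\ker(\mathcal P-1)$, where $\mathcal PY(t):=d\gamma^{-1}Y(t+1)$ acts on the $2d$-dimensional space of Jacobi fields along $c$. Right-invariant vector fields are Killing. They restrict to a $d$-dimensional invariant subspace, on which $\mathcal P$ has the eigenvalues of $A^{-1}$. So the generalized eigenspace of $\mathcal P$ for the eigenvalue $1$ has dimension at most $2d-2$. It contains $t\dot c$, which is not fixed, since $\mathcal P(t\dot c)=t\dot c+\dot c$. The nullity is therefore at most $2d-3$.
\end{proof}

\subsection{Admissible elements}
\begin{lemma}\label{l:thick}
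Only finitely many types have length below a given bound. The set of admissible elements is thick.
\end{lemma}

\begin{proof}
The first claim follows from $\ell(Z,k)^2>2\pi k|Z|$. Fix a primitive $Z_0$ and put $\tau=|Z_0|$. By \eqref{e:length}, $\ell(qZ_0,1)\in2\pi\Z$ only if $q\tau=\pi(j^2+1)$ for an integer $j$. The gaps between these numbers tend to infinity. So it suffices to check the parity condition for one of any two consecutive large $q$.

There is nothing to check if $n$ is even. If $n$ is odd, then $m=1$ and $\Lambda=\Z Z_0$. An equality $\ell(\pm q'Z_0,k)=\ell(qZ_0,1)$ reads $k(q'\tau-\pi k)=q\tau-\pi$. If $\tau/\pi$ is irrational, this forces $k=1$. If $\tau/\pi=a/b$ in lowest terms, it reads $k(q'a-kb)=qa-b$. For at least one of any two consecutive $q$ the right side is odd, and then so is $k$.
\end{proof}

\section{Group Fourier Analysis}\label{s:fourier}

Tensors are complex valued in this section. Decompose
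\begin{equation}\label{e:decomp}
L^2(N)=\bigoplus_{\mu\in\Lambda^*\setminus\{0\}}\cH_\mu\ \oplus\bigoplus_{\xi\in\Lambda_\fv^*}\C e^{i\xi\cdot x},
\end{equation}
where $R(0,u)=e^{i\mu\cdot u}$ on $\cH_\mu$. The projections onto the summands preserve smoothness and commute with $R$. Hence they commute with $I_{\nu,Z}$, $\delta$ and $\delta^*$, and we may treat each summand separately. Throughout, $\cZ$ is a thick set. A unit vector $\lambda\in\fz$ is called \emph{rational} if it is a multiple of an element of $\Lambda$.

\subsection{The slice formula}
Fix $\mu\in\Lambda^*\setminus\{0\}$ and a rational $\lambda$ with $\kappa:=\mu\cdot\lambda>0$. Regard $\fv$ as a complex vector space through $J:=J_\lambda$, and put
\[
A_\nu:=\tfrac12(\nu-iJ\nu),\qquad \bar A_\nu:=\tfrac12(\nu+iJ\nu).
\]
These vector fields are linear and conjugate linear in $\nu$, respectively. On the smooth functions in $\cH_\mu$,
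\begin{equation}\label{e:ccr}
A_\nu^*=-\bar A_\nu,\qquad [A_\nu,\bar A_\nu]=-\tfrac\kappa2|\nu|^2.
\end{equation}
For $\nu\ne0$ it follows that $\bar A_\nu$ is injective there. So is $\nu$ itself, since $\nu f=0$ gives $i\kappa|\nu|^2\|f\|^2=\langle[\nu,J\nu]f,f\rangle=0$.

Let $|\nu|=1$. The span of $\nu,J\nu,\lambda$ is a Heisenberg algebra. By the Stone--von Neumann theorem, $\cH_\mu\cong\ell^2(\N)\otimes\mathcal K$ for a Hilbert space $\mathcal K$, with $\mathsf a:=\sqrt{2/\kappa}\,A_\nu$ acting by $\mathsf a e_s=\sqrt s\,e_{s-1}$. Write $f=\sum_{s\geq0}e_s\otimes f^{(s)}$, and set $f^{(s)}=0$ for $s<0$. The coefficients of a smooth function decrease rapidly.

The next lemma is the analog, for Riemannian helices and with an angular weight, of the weighted shift in \cite{Fl21,Fl23}. Here $L_s^{(\beta)}$ is the Laguerre polynomial.

\begin{lemma}[Slice Formula]\label{l:slice}
Let $c$ be the helix \eqref{e:helix} of type $(Z,1)$. Put $t:=\kappa r^2/2$ and $K:=\mu\cdot Z/2\pi=t+\kappa\in\Z$. Let $j,l\geq-K$ be integers and $f\in\cH_\mu$. The coefficient of index $K+l$ of $\frac1{2\pi}\int_0^{2\pi}e^{ij\theta}R(c(\theta))f\,d\theta$ is zero if $l<j$, and otherwise equals
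\[
\sqrt{\frac{(l-j)!}{(K+l)!}}\,(-i\sqrt t)^{K+j}e^{-t/2}\,L_{l-j}^{(K+j)}(t)\,f^{(l-j)}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:helix}, $R(c(\theta))=e^{iK\theta}\exp(\alpha\mathsf a^*-\bar\alpha\mathsf a)$ with $\alpha=-i\sqrt t\,e^{-i\theta}$. The matrix entry of the exponential from $e_s$ to $e_b$ depends on $\theta$ through the factor $e^{-i(b-s)\theta}$. For $b\ge s$ it is $\sqrt{s!/b!}\,\alpha^{b-s}e^{-t/2}L_s^{(b-s)}(t)$; see \cite[Chapter 1]{Fo}. Integration in $\theta$ keeps only the entries with $b-s=K+j$.
\end{proof}

\subsection{Nonzero central frequency}
\begin{proposition}\label{p:nonzero}
Let $h$ be smooth with coefficients in $\cH_\mu$, $\mu\neq0$. If $I_{\nu,Z}h=0$ for all $Z\in\cZ$ and all $\nu$, then $h$ is potential.
\end{proposition}

\begin{proof}
We solve $h=\delta^*w$ on the Heisenberg subalgebras and then glue the solutions. Restriction to totally geodesic subgroups is also used, for functions, in \cite{PS}.

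Fix $\lambda$ as above. For $p=\nu+\tau\lambda$, with $\nu\in\fv$ and $\tau\in\R$, write
\begin{align*}
h(p,p)&=f_2(\nu)+f_0(\nu)+f_{-2}(\nu)+\tau\big(f_1(\nu)+f_{-1}(\nu)\big)+\tau^2f_*,\\
w(p)&=w_1(\nu)+w_{-1}(\nu)+\tau w_*,
\end{align*}
where a term with index $j$ is multiplied by $e^{ij\theta}$ when $\nu$ is replaced by $e^{\theta J}\nu$. By \eqref{e:dstar}, the equation $h=\delta^*w$ on $\fv\oplus\R\lambda$ is the system
\begin{equation}\label{e:system}
\begin{aligned}
f_2&=A_\nu w_1,& f_0&=A_\nu w_{-1}+\bar A_\nu w_1,& f_{-2}&=\bar A_\nu w_{-1},\\
f_1&=A_\nu w_*+i(\kappa+1)w_1,& f_{-1}&=\bar A_\nu w_*+i(\kappa-1)w_{-1},& f_*&=i\kappa w_*.
\end{aligned}
\end{equation}
Since $\kappa>0$, we may subtract a potential tensor and assume in Steps 1 and 2 that $f_*=f_1=0$.

\emph{Step 1: one complex line.} Fix a unit vector $\nu$, and evaluate the $f_j$ at $\nu$. Then
\[
h(p(\theta),p(\theta))=r^2\big(e^{2i\theta}f_2+f_0+e^{-2i\theta}f_{-2}\big)+re^{-i\theta}f_{-1}.
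\]
Infinitely many $Z\in\cZ$ are positive multiples of $\lambda$. Apply Lemma \ref{l:slice} to those with $K\ge2$. For $l=-2$ only $f_{-2}$ contributes, and we get $f_{-2}^{(0)}=0$. Hence $f_{-2}=\bar A_\nu\phi$ for some $\phi\in\cH_\mu$ with rapidly decreasing coefficients.

The function $\theta\mapsto re^{-i\theta}R(c(\theta))\phi$ is periodic, and its derivative is
\[
R(c(\theta))\big(r^2A_\nu\phi+r^2e^{-2i\theta}\bar A_\nu\phi+i(\kappa-1)re^{-i\theta}\phi\big).
\]
So the integral \eqref{e:xray} still vanishes if we replace $f_{-2}$, $f_0$ and $f_{-1}$ by
\[
0,\qquad F_0:=f_0-A_\nu\phi,\qquad F_{-1}:=f_{-1}-i(\kappa-1)\phi.
\]
Apply Lemma \ref{l:slice} again, with $l\geq-1$. Cancel the common factor $(-i\sqrt t)^Ke^{-t/2}/\sqrt{(K+l)!}$, and substitute $r^2=2t/\kappa$ and $K=t+\kappa$. We obtain
\begin{equation}\label{e:poly}
C_2\,t^2L_{l-2}^{(t+\kappa+2)}(t)\,f_2^{(l-2)}+C_0\,t\,L_l^{(t+\kappa)}(t)\,F_0^{(l)}+C_{-1}\,L_{l+1}^{(t+\kappa-1)}(t)\,F_{-1}^{(l+1)}=0.
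\end{equation}
The constants $C_j$ are nonzero and independent of $t$, and terms with a negative index are omitted.

Now $L_s^{(\beta)}(t)$ is a polynomial in $(\beta,t)$. So \eqref{e:poly} is a polynomial identity in $t$. It holds for infinitely many $t$, hence for all $t$. Moreover
\[
L_s^{(\beta)}(0)=\frac{(\beta+1)\cdots(\beta+s)}{s!}>0\qquad\text{for }\beta>-1.
\]
Thus the three scalar polynomials in \eqref{e:poly} vanish at $t=0$ to orders exactly $2$, $1$ and $0$, and they are linearly independent. It follows that $f_2=F_0=F_{-1}=0$. Extending $\phi=\phi(\nu)$ homogeneously of degree one, we have for all $\nu\neq0$
\begin{equation}\label{e:leaf}
f_2=0,\qquad f_0=A_\nu\phi,\qquad f_{-2}=\bar A_\nu\phi,\qquad f_{-1}=i(\kappa-1)\phi.
\end{equation}

\emph{Step 2: $\phi$ is conjugate linear and smooth.} By \eqref{e:ccr} and \eqref{e:leaf},
\[
-\tfrac\kappa2|\nu|^2\phi(\nu)=A_\nu f_{-2}(\nu)-\bar A_\nu f_0(\nu)=:P(\nu).
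\]
In unitary coordinates $P=\sum_j\nu_jP_j(\bar\nu)$, where each $P_j$ is a homogeneous quadratic polynomial with smooth coefficients in $\cH_\mu$. Also $\bar A_\nu P=-\frac\kappa2|\nu|^2f_{-2}$. Comparing coefficients of $\nu_j$ gives $\bar A_\nu P_j=-\frac\kappa2\bar\nu_jf_{-2}$. Since $\bar A_\nu$ is injective, $\bar\nu_kP_j=\bar\nu_jP_k$ for all $j,k$. Therefore $P_j=\bar\nu_jP'(\bar\nu)$ for a single linear form $P'$; for $n=1$ this is automatic. Thus $\phi=-\frac2\kappa P'$, and $w_{-1}=\phi$, $w_1=w_*=0$ solves \eqref{e:system}.

\emph{Step 3: varying $\lambda$.} Return to the original $h$. For each rational $\lambda$ with $\mu\cdot\lambda>0$, we have found a linear form $w^\lambda$ on $\fv\oplus\R\lambda$, with smooth values in $\cH_\mu$, such that $h=\delta^*w^\lambda$ on that subspace. In particular $h(\nu,\nu)=\nu\,w^\lambda(\nu)$. Since $\nu$ acts injectively, the restriction of $w^\lambda$ to $\fv$ is independent of $\lambda$. Extend this restriction by zero on $\fz$ and subtract its image under $\delta^*$ from $h$. With $b(\lambda):=w^\lambda(\lambda)$ we are left with
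\[
h(\nu,\nu)=0,\qquad 2h(\nu,\lambda)=\nu\,b(\lambda),\qquad h(\lambda,\lambda)=i(\mu\cdot\lambda)\,b(\lambda).
\]
By the second identity and injectivity, every linear relation among these $\lambda$ also holds among the $b(\lambda)$. So $b$ extends to a linear form on $\fz$. The $\lambda$ in question are dense in a hemisphere, so the identities hold for all $\lambda\in\fz$. They say that $h=\delta^*b$, with $b$ extended by zero on $\fv$.
\end{proof}

\subsection{Zero central frequency}
\begin{proposition}\label{p:zero}
Let $h=e^{i\xi\cdot x}H$, where $\xi\in\Lambda_\fv^*\setminus\{0\}$ and $H$ is left-invariant. If $I_{\nu,Z}h=0$ for all $Z\in\cZ$ and all $\nu$, then $h$ is potential.
\end{proposition}

\begin{proof}
Let $\lambda$ be rational and $J=J_\lambda$. Let $\nu\perp\xi$ be a unit vector with $\rho:=-\xi\cdot J\nu>0$. Up to sign, such $\nu$ are dense in the unit sphere of $\xi^\perp\subset\fv$. Along \eqref{e:helix} we have $\xi\cdot x=r\rho\cos\theta$ and $p=r\cos\theta\,\nu+r\sin\theta\,J\nu+\lambda$. In terms of the Bessel functions $\mathsf J_0$ and $\mathsf J_1$, the equation $I_{\nu,Z}h=0$ becomes
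\[
\big(r^2H(\nu,\nu)+H(\lambda,\lambda)\big)\mathsf J_0(r\rho)+r\Big(\frac{H(J\nu,J\nu)-H(\nu,\nu)}\rho+2iH(\nu,\lambda)\Big)\mathsf J_1(r\rho)=0.
\]
Here $r^2=|Z|/\pi-2$. By thickness these radii tend to infinity with gaps tending to zero, so $r\rho$ accumulates at every point modulo $2\pi$. Recall that
\[
\sqrt{\pi s/2}\;\mathsf J_0(s)=\cos(s-\tfrac\pi4)+o(1),\qquad \sqrt{\pi s/2}\;\mathsf J_1(s)=\sin(s-\tfrac\pi4)+o(1).
\]
Passing to suitable subsequences, we find in turn that the coefficients of $r^2\mathsf J_0$, of $r\mathsf J_1$ and of $\mathsf J_0$ vanish.

In particular $H(\nu,\nu)=0$ on $\xi^\perp$. So $H(\nu,\nu)=i(\xi\cdot\nu)w(\nu)$ on $\fv$, for a linear form $w$ vanishing on $\fz$. After subtracting $\delta^*(e^{i\xi\cdot x}w)$ we may assume that $H=0$ on $\fv\times\fv$. The other two coefficients then give $H(\nu,\lambda)=0$ and $H(\lambda,\lambda)=0$. By density these hold for all $\nu\in\xi^\perp$ and all $\lambda\in\fz$. Hence $2H(\nu,\lambda)=i(\xi\cdot\nu)b(\lambda)$ for a linear form $b$ vanishing on $\fv$, and $h=\delta^*(e^{i\xi\cdot x}b)$.
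\end{proof}

\section{Proofs of the Main Theorems}\label{s:proofs}

\subsection{The kernel of the X-ray transform}
\begin{proof}[Proof of Theorem \ref{t:kernel}]
Part 1. Each component of $h$ in \eqref{e:decomp} is solenoidal. By Propositions \ref{p:nonzero} and \ref{p:zero}, each nonconstant component is also potential, hence zero. So $h$ is left-invariant, and
\[
0=I_{\nu,Z}h=\pi r^2\big(h(\nu,\nu)+h(J_\lambda\nu,J_\lambda\nu)\big)+2\pi h(\lambda,\lambda).
\]
Two different radii give $h(\lambda,\lambda)=0$ for every rational $\lambda$, and so for every $\lambda$.

Part 2. Suppose that $h$ integrates to zero over all closed geodesics. Part 1 applies. Given $(x_0,u_0)\in\Gamma$ with $x_0\neq0$, choose $x$ with $[x,x_0]=u_0$. The geodesic $t\mapsto(x,0)(tx_0,0)$ is closed in $N$, so $h(x_0,x_0)=0$. Hence $h$ vanishes on $\fv\times\fv$. Only its mixed block $B$ remains, and $B\in\fB$ by \eqref{e:solenoidal}.

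Conversely, the integral of this tensor along a closed geodesic is $2\langle B\int\dot x,v\rangle$. By the proof of Lemma \ref{l:index}, either $v=0$ or $\int\dot x=0$.
\end{proof}

\subsection{Heat invariants}
The heat invariants $a_k(g)$ are the coefficients in the small-time expansion of $\tr e^{-t\Delta_g}$. Each is the integral of a complete contraction polynomial in the curvature tensor $\mathrm{Rm}$ and its covariant derivatives, homogeneous of weight $2k$, where $\nabla^j\mathrm{Rm}$ has weight $j+2$. For $k\geq3$, Gilkey's formula \cite{Gi,BGO} states that
\begin{equation}\label{e:gilkey}
a_k(g)=c_k\int\Big((k^2-k-1)|\nabla^{k-2}\Scal|^2+2|\nabla^{k-2}\Ric|^2+Q_k\Big)\,d\mathrm{vol}_g,
\end{equation}
where $c_k\neq0$ and every term of $Q_k$ has at least three curvature factors.

\begin{proof}[Proof of Theorem \ref{t:compact}]
The $L^2$ gradient of $a_k$ at $g_0$ is a natural tensor. Its lift to the universal cover is invariant under a transitive isometry group, so it is determined by its value at one point. These gradients therefore span a finite-dimensional space. Choose $k_0\geq2$ so that the gradients of $a_0,\dots,a_{k_0}$ span it.

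Fix $k>k_0$. There is a combination $F=a_k-\sum_{i\le k_0}b_ia_i$ whose gradient vanishes at $g_0$. The gradient is local, so it also vanishes at $g_j'$. Since $F(g_j)=F(g_j')$, Taylor's formula gives
\[
\int_0^1(1-s)\,F''(g_j'+sf_j)(f_j,f_j)\,ds=0.
\]
After integration by parts, $F''(g)(f,f)$ is the integral of a quadratic expression in the derivatives of $f$ of order at most $k$. Its coefficients depend continuously on $g\in C^\infty$. Hence
\begin{equation}\label{e:small}
F''(g_0)(f_j,f_j)=o(\|f_j\|_k^2).
\end{equation}

Terms with $2k$ derivatives on the two copies of $f$ arise only by linearizing both curvature factors in the quadratic part of \eqref{e:gilkey}. Writing $\Scal'$ and $\Ric'$ for the linearizations at $g_0$, we get
\[
\frac{F''(g_0)(f,f)}{2c_k}=(k^2-k-1)\|\nabla^{k-2}\Scal'f\|_0^2+2\|\nabla^{k-2}\Ric'f\|_0^2+O(\|f\|_k\|f\|_{k-1}).
\]
On tensors with $f(\xi,\cdot)=0$, the principal symbol of $\Ric'$ is $\frac12(|\xi|^2f+(\tr f)\,\xi\otimes\xi)$, which is injective. So the pair $(\Ric',\delta)$ is overdetermined elliptic, and for $\delta f=0$,
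\[
\|f\|_k\le C\big(\|\nabla^{k-2}\Ric'f\|_0+\|f\|_{k-1}\big).
\]
Together with \eqref{e:small} this gives $\|f_j\|_k\le C\|f_j\|_{k-1}$ for large $j$. By interpolation, $\|f_j\|_k\le C\|f_j\|_0$ for large $j$. Thus $f_j/\|f_j\|_0$ is bounded in every $H^k$, and a subsequence converges in $C^\infty$.
\end{proof}

\subsection{The trace formula}
We use the approach of \cite{CdV73,CdV07}, which writes the trace as an integral over closed geodesic polygons. This form displays the dependence on the metric.

Let $\chi\in C_c^\infty(0,\infty)$, and let $S$ be an integer so large that $\sqrt{\max\supp\chi}/S$ is less than half the injectivity radius of $g_0$. For $g$ near $g_0$, the kernel of $\chi(\hbar^2\Delta_g)e^{-i\hbar\Delta_g/2S}$ is
\begin{equation}\label{e:param}
\Big(\frac S{2\pi i\hbar}\Big)^{d/2}e^{iSd_g(x,y)^2/2\hbar}\,b_g(x,y;\hbar)+O(\hbar^\infty).
\end{equation}
The amplitude is supported where $S^2d_g^2\in\supp\chi$. It satisfies $b_g=\chi(S^2d_g^2)\,\Theta_g^{-1/2}+O(\hbar)$ in $C^\infty$, where $\Theta_g>0$ is the volume density in normal coordinates.

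This is the standard short-time parametrix. To obtain it, write the operator as $\frac1{2\pi}\int\widehat\psi(t)\cos(t\sqrt{\Delta_g})\,dt$ with $\psi(s)=\chi(\hbar^2s^2)e^{-i\hbar s^2/2S}$. The function $\widehat\psi$ is negligible unless $S^2t^2$ is near $\supp\chi$. For those $t$ one inserts the Hadamard parametrix \cite[Chapter 2]{So} and applies stationary phase. Each estimate involves finitely many derivatives of $g$, so \eqref{e:param} is uniform along any sequence converging to $g_0$ in $C^\infty$.

\begin{proof}[Proof of Theorem \ref{t:linear}]
Let $Z$ be admissible and $\ell=\ell(Z,1)$. By Lemma \ref{l:thick}, there is a closed interval around $\ell$ that contains no point of $2\pi\Z$ and no other length $\ell(Z',k)$. Choose $\chi\geq0$ with $\chi(\ell^2)>0$, supported in the squares of the interior points of this interval. The quantity
\[
T(g,\hbar):=\tr\big(\chi(\hbar^2\Delta_g)^Se^{-i\hbar\Delta_g/2}\big)
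\]
depends only on the spectrum of $g$. By \eqref{e:param},
\begin{equation}\label{e:trace}
T(g,\hbar)=\Big(\frac S{2\pi i\hbar}\Big)^{Sd/2}\int_{M^S}e^{iE_g/\hbar}\beta_g+O(\hbar^\infty),\qquad E_g:=\frac S2\sum_{i\in\Z/S}d_g(x_i,x_{i+1})^2.
\end{equation}
Here $\beta_g$ is the product of the amplitudes and volume densities, and $E_g$ is the energy of the closed polygon with vertices $x_i$. The critical points of $E_g$ in $\supp\beta_g$ are closed geodesics with equally spaced vertices and with length in our interval. Their index and nullity agree with those on the loop space, by the finite-dimensional approximation of \cite[\S16]{Mi} and \cite{CdV73}.

Fix $\sigma>0$ and put $\hbar_j:=\eps_j/\sigma$. On a neighborhood of the supports,
\[
\hbar_j^{-1}\big(E_{g_j}-E_{g_{B_j}}\big)\longrightarrow\sigma\,\frac d{ds}\Big|_{s=0}E_{g_0+sh}\quad\text{in }C^\infty.
\]
At a closed geodesic $c$ the limit equals $\sigma W(c)$, where $W(c):=\frac12\int_0^1h(\dot c,\dot c)\,dt$. We may therefore regard \eqref{e:trace}, at $(g_j,\hbar_j)$, as an oscillatory integral with phase $E_{g_{B_j}}$ and an amplitude that converges in $C^\infty$. Split it by a fixed partition of unity adapted to the critical set of $E_{g_0}$.

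Let $\mathcal C$ be the set of closed helices of length $\ell$. By Lemma \ref{l:index} it is a compact nondegenerate critical manifold of dimension $D$. By admissibility its index is divisible by $4$ on every component. The map $\Phi_B^{-1}$ carries the helices of $g_0$ to those of $g_B$ and fixes the center. So for small $B$ the manifold $\mathcal C$ moves smoothly to a nondegenerate critical manifold of $E_{g_B}$, with the same index and the same critical value $\ell^2/2$. Stationary phase with parameters shows that a neighborhood of $\mathcal C$ contributes
\begin{equation}\label{e:leading}
(2\pi i\hbar_j)^{-D/2}e^{i\ell^2/2\hbar_j}\Big(\int_{\mathcal C}e^{i\sigma W}d\omega+o(1)\Big)
\end{equation}
to $T(g_j,\hbar_j)$. Here $\omega$ is a smooth positive density that depends only on $g_0$, $\chi$ and $S$.

At every other critical point, the Hessian of $E_{g_0}$ has rank at least $Sd-D+1$, by Lemma \ref{l:index}. Near such a point choose $Sd-D+1$ coordinates in which the Hessian is nondegenerate. This persists for small $B$, and stationary phase in those coordinates alone bounds the contribution by $O(\hbar_j^{-(D-1)/2})$. Finitely many such neighborhoods cover the remaining critical points, and the rest of the integral is $O(\hbar_j^\infty)$.

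Thus $T(g_j,\hbar_j)$ equals \eqref{e:leading}. The same computation gives $T(g_0,\hbar_j)$, with $W$ replaced by $0$. The two traces are equal, so
\[
\int_{\mathcal C}\big(1-\cos(\sigma W)\big)\,d\omega=0.
\]
This holds for every $\sigma>0$, hence $W=0$ on $\mathcal C$. On the helices of type $(Z,1)$, the values of $W$ are those of $\pi I_{\nu,Z}h$.
\end{proof}

\subsection{Spectral rigidity}
\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $g_j\to g_0$ in $C^\infty$, that each $g_j$ is isospectral to $g_0$, and that no $g_j$ is isometric to a $g_B$ with $B\in\fB$. By Lemma \ref{l:gauge} we may assume that $\delta g_j=0$.

The constant component of $g_j$ in \eqref{e:decomp} is left-invariant and solenoidal. By \eqref{e:solenoidal} its mixed block $B_j$ lies in $\fB$, and $g_{B_j}$ is solenoidal as well. Clearly $B_j\to0$. If $m=1$ then $B_j=0$, so in all cases $g_{B_j}$ is a metric on $M$. It is locally isometric to $g_0$ and has the same volume, so it has the same heat invariants.

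Put $f_j:=g_j-g_{B_j}\neq0$ and $\eps_j:=\|f_j\|_0$. By Theorem \ref{t:compact} we may assume that $f_j/\eps_j\to h$ in $C^\infty$. Then $\|h\|_0=1$ and $\delta h=0$, and the constant component of $h$ has zero mixed block. By Theorem \ref{t:linear}, Lemma \ref{l:thick} and Part 1 of Theorem \ref{t:kernel}, the tensor $h$ is left-invariant and vanishes on $\fz\times\fz$. Only its restriction to $\fv\times\fv$ remains.

Let $\xi\in\Lambda_\fv^*$. For any left-invariant metric $g$, the function $\varphi=e^{i\xi\cdot x}$ on $N$ is an eigenfunction of $\Delta_g$ with eigenvalue $g^{-1}(\xi,\xi)$. This eigenvalue is $|\xi|^2$ for every $g_B$, and its derivative at $g_0$ in the direction $h$ is $-h(\xi,\xi)$. Hence, uniformly on $N$,
\begin{equation}\label{e:quasi}
\Delta_{g_j}\varphi=\big(|\xi|^2-\eps_jh(\xi,\xi)\big)\varphi+o(\eps_j).
\end{equation}
If $\Pi\ne\Gamma$, replace $\varphi$ by the sum of its translates under $\Pi/\Gamma$. This is a function on $M$ and still satisfies \eqref{e:quasi}. It is nonzero when $\xi$ has trivial stabilizer in $\Pi/\Gamma$, which holds outside finitely many proper subspaces of $\fv$.

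By \eqref{e:quasi}, the number $|\xi|^2-\eps_jh(\xi,\xi)$ lies within $o(\eps_j)$ of the spectrum of $g_j$. That spectrum is a fixed discrete set containing $|\xi|^2$, so $h(\xi,\xi)=0$. A quadratic form that vanishes at all lattice points outside finitely many proper subspaces is zero. Thus $h=0$, contradicting $\|h\|_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Theorem \ref{t:main} shows that (a) implies (b), and it gives the last statement. The converse is the theorem of Gordon and Wilson quoted in Section \ref{s:htype}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:deform}]
Let $\mathcal T$ be the set of $t$ for which $g(t)$ is isometric to some $g_B$, where only $B=0$ is allowed if $m=1$. Then $0\in\mathcal T$. The manifold $(\Gamma\backslash G,g_B)$ is isometric to the $H$-type manifold $(\Phi_B(\Gamma)\backslash G,g_0)$, and $\Phi_B^*g_{B'}=g_{B+B'}$. So $\mathcal T$ is open by Theorem \ref{t:main}.

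Suppose that $t_i\to t$ and that $g(t_i)$ is isometric to $g_{B_i}$. The maps $\Phi_B$ with $B$ in the lattice $\Hom(\Lambda_\fv,\Lambda)$ preserve $\Gamma$. We may therefore take the $B_i$ bounded, and then assume $B_i\to B$. By the Arzel\`a--Ascoli theorem, a subsequence of the isometries converges to a distance-preserving bijection from $(M,g(t))$ to $(M,g_B)$. This is a Riemannian isometry by the Myers--Steenrod theorem. So $\mathcal T$ is closed, and $\mathcal T=[0,1]$.
\end{proof}

\section{Concluding Remarks}\label{s:concl}
The neighborhood in Theorem \ref{t:main} comes from a compactness argument, and we have no estimate of its size. We do not prove the global statement asked for in \cite{LSS}, that an arbitrary manifold isospectral to a Nil manifold is locally isometric to it.

The $H$-type condition enters in two places. It makes every geodesic with $\dot x\ne0$ and $v\ne0$ a helix in a Heisenberg subgroup, which gives the slice formula. It also makes the closed helices the largest families of closed geodesics, so that they dominate the trace. Theorem \ref{t:compact} does not use this condition. It would be interesting to know whether Theorem \ref{t:A}, with the Gordon--Wilson family of the given metric, holds on every two-step nilmanifold.

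\appendix
\section{Solenoidal gauge}\label{s:gauge}
The following is a form of Ebin's slice theorem \cite{Ebin}.

\begin{lemma}\label{l:gauge}
Let $g_j\to g_0$ in $C^\infty$ on a closed manifold. For large $j$ there are diffeomorphisms $\varphi_j$ such that $\delta(\varphi_j^*g_j)=0$ and $\varphi_j^*g_j\to g_0$ in $C^\infty$.
\end{lemma}

\begin{proof}
For a small vector field $X$ let $\varphi_X(y):=\exp_yX(y)$, using the metric $g_0$. The map $(X,g)\mapsto\delta(\varphi_X^*g)$ is $C^1$ from $C^{2,\alpha}\times C^4$ to $C^{0,\alpha}$. It vanishes at $(0,g_0)$, and its values are orthogonal to the Killing fields. Its derivative in $X$ at $(0,g_0)$ is the self-adjoint elliptic operator $2\delta\delta^*$, whose kernel is the space of Killing fields. The implicit function theorem, on the orthogonal complement of that space, gives $X_j\to0$ in $C^{2,\alpha}$ with $\delta(\varphi_{X_j}^*g_j)=0$.

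This equation is a quasilinear elliptic system for $X_j$, with coefficients bounded in $C^\infty$. By the Schauder estimates, $X_j$ is bounded in every $C^{k,\alpha}$. By interpolation, $X_j\to0$ in $C^\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Au} L. Auslander, \emph{Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups}, Ann. of Math. 71 (1960).
\bibitem{BE} M. Berger and D. Ebin, \emph{Some decompositions of the space of symmetric tensors on a Riemannian manifold}, J. Differential Geom. 3 (1969).
\bibitem{BGO} T. Branson, P. Gilkey and B. {\O}rsted, \emph{Leading terms in the heat invariants}, Proc. Amer. Math. Soc. 109 (1990).
\bibitem{CdV73} Y. Colin de Verdi\`ere, \emph{Spectre du laplacien et longueurs des g\'eod\'esiques p\'eriodiques II}, Compositio Math. 27 (1973).
\bibitem{CdV07} Y. Colin de Verdi\`ere, \emph{Spectrum of the Laplace operator and periodic geodesics: thirty years after}, Ann. Inst. Fourier 57 (2007).
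\bibitem{CS} C. Croke and V. Sharafutdinov, \emph{Spectral rigidity of a compact negatively curved manifold}, Topology 37 (1998).
\bibitem{Eb} P. Eberlein, \emph{Geometry of 2-step nilpotent groups with a left invariant metric}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).
\bibitem{Ebin} D. Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15 (1970).
\bibitem{Fl21} S. Flynn, \emph{Injectivity of the Heisenberg X-ray transform}, J. Funct. Anal. 280 (2021).
\bibitem{Fl23} S. Flynn, \emph{Injectivity and stability for the sub-Riemannian X-ray transform on H-type groups}, arXiv preprint (2023).
\bibitem{Fo} G. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.
\bibitem{Gi} P. Gilkey, \emph{Leading terms in the asymptotics of the heat equation}, Contemp. Math. 73 (1988).
\bibitem{Go} C. Gordon, \emph{Isospectral closed Riemannian manifolds which are not locally isometric}, J. Differential Geom. 37 (1993).
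\bibitem{GSS} C. Gordon, D. Schueth and C. Sutton, \emph{Spectral isolation of bi-invariant metrics on compact Lie groups}, Ann. Inst. Fourier 60 (2010).
\bibitem{GW84} C. Gordon and E. Wilson, \emph{Isospectral deformations of compact solvmanifolds}, J. Differential Geom. 19 (1984).
\bibitem{GW86} C. Gordon and E. Wilson, \emph{The spectrum of the Laplacian on Riemannian Heisenberg manifolds}, Michigan Math. J. 33 (1986).
\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).
\bibitem{HKLV} J. Henheik, V. Kaloshin, Y. Li and A. Vig, \emph{Spectral rigidity of two-dimensional Liouville tori}, arXiv:2511.10398.
\bibitem{HZ} H. Hezari and S. Zelditch, \emph{One can hear the shape of ellipses of small eccentricity}, Ann. of Math. 196 (2022).
\bibitem{Ka} A. Kaplan, \emph{Riemannian nilmanifolds attached to Clifford modules}, Geom. Dedicata 11 (1981).
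\bibitem{Ku} R. Kuwabara, \emph{On the characterization of flat metrics by the spectrum}, Comment. Math. Helv. 55 (1980).
\bibitem{LSS} S. Lin, B. Schmidt and C. Sutton, \emph{Geometric structures and the Laplace spectrum}, arXiv:1905.11454.
\bibitem{Mi} J. Milnor, \emph{Morse Theory}, Princeton University Press, 1963.
\bibitem{OP} H. Ouyang and H. Pesce, \emph{D\'eformations isospectrales sur les nilvari\'et\'es de rang deux}, C. R. Acad. Sci. Paris S\'er. I 314 (1992).
\bibitem{PS} N. Peyerimhoff and E. Samiou, \emph{The X-ray transform on 2-step nilpotent Lie groups of higher rank}, arXiv:1601.04614.
\bibitem{Sh} V. Sharafutdinov, \emph{Local audibility of a hyperbolic metric}, Siberian Math. J. 50 (2009), 929--944.
\bibitem{So} C. Sogge, \emph{Hangzhou Lectures on Eigenfunctions of the Laplacian}, Princeton University Press, 2014.
\bibitem{Ta} S. Tanno, \emph{A characterization of the canonical spheres by the spectrum}, Math. Z. 175 (1980).
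\bibitem{Wi} E. Wilson, \emph{Isometry groups on homogeneous nilmanifolds}, Geom. Dedicata 12 (1982).
\end{thebibliography}
\end{document}
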